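\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Aff}{\mathrm{Aff}^{+}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Veech Groups without Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every affine pseudo-Anosov map of irrational trace has a power that lifts to a ramified double cover whose Veech group has no parabolic element. We deduce that, over every real quadratic field and in every genus at least six, there are infinitely generated Veech groups with no cusp at all. We also show that branch points can cut a finitely generated affine group over a real quadratic field down to a virtually cyclic hyperbolic group exactly when its Galois conjugate is discrete.
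\end{abstract}

\maketitle

\section{Introduction}

Veech \cite{V} showed that the linear flow on a translation surface is especially simple when the derivatives of its affine diffeomorphisms form a lattice. Which Fuchsian groups arise as such Veech groups is a central open question, see Problem 5 of \cite{HMSZ}. Infinitely generated examples were found by Hubert and Schmidt \cite{HS1} and by McMullen \cite{Mc2}. Both constructions work by producing a dense set of parabolic directions. Hubert and Schmidt \cite{HS2} went on to show that their examples, which are coverings of Veech surfaces ramified above one suitable regular point, have infinitely many cusps.

It is much harder to show that a Veech group is small, since infinitely many directions must then be excluded at once. Once the group contains a hyperbolic element, all periods are algebraic up to a linear change of coordinates, and no argument by genericity is available. The known way to exclude parabolic elements is due to Hubert and Lanneau \cite{HL}: they cannot occur if the trace field fails to be totally real. Here we exclude them by a congruence condition on branch points. With five regular branch points in place of one, the construction of \cite{HS1} can lose all of its cusps and still give an infinitely generated group.

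\begin{thm}\label{thmNoCusps}
For any genus $g\ge 6$ and any real quadratic field $K$, there is a translation surface $(X,\omega)$ of genus $g$ and trace field $K$ whose Veech group is infinitely generated, is of the first kind, and has no parabolic element. The direction of every saddle connection of $(X,\omega)$ is completely periodic.
\end{thm}

Thus the Teichm\"uller complex geodesic of $(X,\omega)$ is the image of a hyperbolic orbifold of infinite type that has no cusp.

The removal of cusps requires neither a lattice nor a quadratic field. It applies to every pseudo-Anosov map with orientable foliations, apart from those of rational trace. That exception is necessary, as the Veech group is then a lattice \cite{GJ}.

\begin{thm}\label{thmNoParab}
Let $\phi$ be an affine diffeomorphism of a translation surface $(Y,\alpha)$ of genus $g$, and suppose that $D\phi$ is hyperbolic with irrational trace. Then there is a double covering $(X,\omega)\to(Y,\alpha)$, ramified above at most $3g+1$ points, such that a power of $\phi$ lifts to $X$ and the Veech group of $(X,\omega)$ has no parabolic element.
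\end{thm}

In particular, over no totally real field other than $\Q$ does the criterion of \cite{HL} have a converse.

\begin{corol}\label{corFields}
Every totally real number field other than $\Q$ is the trace field of a Veech group that has hyperbolic elements but no parabolic element. It is also the trace field of a pseudo-Anosov map, no power of which arises from Thurston's construction with two multitwists.
\end{corol}

Problem 6 of \cite{HMSZ} asks for more: a Veech group that is cyclic, generated by a hyperbolic element. We do not solve this problem. We do determine, for finitely generated groups over quadratic fields, exactly when branch points remove the remaining hyperbolic elements as well. If $H$ is a group of affine diffeomorphisms and $P$ is a finite set, we write $H_P$ for the subgroup that preserves the union of $P$ and the singularities. If $\sigma$ is an embedding of the trace field, $H^\sigma$ is the Galois conjugate of the group of derivatives of $H$, see \S\ref{periods}.

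\begin{thm}\label{thmDichotomy}
Let $H$ be a non-elementary group of affine diffeomorphisms of a translation surface with trace field $K\neq\Q$, and let $\phi\in H$ be hyperbolic.
\begin{enumerate}
\item[(a)] Suppose that $H$ is finitely generated, and that $H^\sigma$ is discrete for some real embedding $\sigma\ne\mathrm{id}$. Then there is a finite set $P$ of periodic points of $\phi$ such that $\langle\phi\rangle$ is a subgroup of finite index in $H_P$.
\item[(b)] Suppose that the image of $H$ in $\prod_{\sigma\ne\mathrm{id}}\SL(2,\mathbb C)$ is not discrete. Then $H_P$ has the same limit set as $H$, for every finite set $P$ of periodic points of $\phi$.
\end{enumerate}
When $K$ is quadratic and $H$ is finitely generated, the conclusion of {\rm(a)} holds if and only if $H$ has no hyperbolic element whose conjugate is elliptic, that is, none whose dilatation is a Salem number.
\end{thm}

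\begin{corol}\label{corCyclic}
If some non-elementary Veech group is finitely generated and has a discrete real Galois conjugate other than itself, then there is a translation surface whose Veech group contains a hyperbolic cyclic subgroup of finite index.
\end{corol}

Thurston's construction \cite{Th1} gives many groups $H$ as in (a). They are generated by two multitwists, with derivatives
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\-\mu&1\end{smallmatrix}\right)$, and it suffices that some conjugate $\sigma(\mu)\neq\mu$ be larger than $4$. We do not know whether any of these has finite index in its Veech group.

\subsection{Outline}
We recall background in \S\ref{background}. In \S\ref{tools} we attach two invariants to a point with coordinates in the trace field: a torsion class and an offset. The torsion class is used in \S\ref{removing} to prove Theorem \ref{thmNoParab}. The offset is used in \S\ref{infGen} to prove Theorem \ref{thmDichotomy}(b) and Theorem \ref{thmNoCusps}, and in \S\ref{cyclic} to prove Theorem \ref{thmDichotomy}(a).

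\subsection{Comments on Related Work}
Our starting point is the observation, basic to \cite{HS1} and \cite{HS2}, that a marked point must split a cylinder rationally if a parabolic direction is to survive. Torsion classes of points also appear, in the Jacobian, in M\"oller's work on periodic points \cite{Mo}. The use of Galois conjugate coordinates as a measure of complexity goes back to Boshernitzan \cite{Bo} and McMullen \cite{Mc2}; Lehnert \cite{L} applied it to the groups of \cite{HS1}. The functions $u_\gamma$ of \S\ref{cyclic} are versions of the semiconjugacies studied by Fathi \cite{Fa}, and of Bufetov's finitely additive measures \cite{Bu}.

Gottlieb Fenves \cite{GF} has recently shown that a surface on which every cylinder direction is parabolic is a Veech surface. The surfaces of Theorem \ref{thmNoCusps} lie at the other extreme: every cylinder direction is completely periodic, and none is parabolic.

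\section{Background: Affine Diffeomorphisms and Periods}\label{background}

\subsection{Translation Surfaces and Veech Groups}
Let $(Y,\alpha)$ be a closed connected translation surface of genus $g\ge2$, and let $\Sigma$ be its set of singularities. The {\em holonomy} of a path $c$ is $\hol(c)=\int_c\alpha\in\R^2$. The orientation-preserving affine diffeomorphisms form a group $\Aff(Y,\alpha)$. The derivative $D:\Aff(Y,\alpha)\to\SL(2,\R)$ has finite kernel. Its image $\SL(Y,\alpha)$ is discrete and is never cocompact \cite{V}, and its projection to $\PSL(2,\R)$ is the {\em Veech group}.

We apply the words hyperbolic, parabolic and non-elementary to affine diffeomorphisms and their groups by way of $D$. The limit set of $D(H)$ is denoted by $\mathcal L(H)$.

A hyperbolic $\phi$ is pseudo-Anosov. Its periodic points are dense, and each of its non-zero powers has finitely many fixed points. We use the following fact, Theorem 5.3 of \cite{Mc1}.

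\begin{enumerate}
\item[(F1)] If $D\phi$ has an eigenvalue $\lambda>1$, then $\lambda$ is a simple eigenvalue for the action of $\phi$ on $H^1(Y;\R)$, and all other eigenvalues have smaller absolute value.
\end{enumerate}

\subsection{The Trace Field}\label{periods}
Let $\Lambda_0=\hol H_1(Y;\Z)$ and $\Lambda=\hol H_1(Y,\Sigma;\Z)$ be the groups of absolute and of relative periods. Suppose that $\Aff(Y,\alpha)$ has a hyperbolic element $\phi$. The following is Theorem 28 of \cite{KS}, together with Theorems 9.4 and 9.5 of \cite{Mc2}.

\begin{enumerate}
\item[(F2)] The {\em trace field} $K=\Q(\tr D\phi)\subset\R$ does not depend on $\phi$. After a linear change of coordinates, each of $\Lambda_0$ and $\Lambda$ spans $K^2$ over $\Q$.
\end{enumerate}

We always use such coordinates, so that $\SL(Y,\alpha)\subset\SL(2,K)$, and we let $d=[K:\Q]$. Both $\Lambda_0$ and $\Lambda$ are lattices in $K^2\otimes_\Q\R\cong\R^{2d}$. An embedding $\sigma:K\to\mathbb C$ acts on vectors and matrices entrywise, and we set $H^\sigma=\{(Dh)^\sigma\,|\,h\in H\}$.

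\subsection{Ramified Coverings}\label{coverings}
Let $P$ be a non-empty finite set of regular points. If $P$ has even cardinality, let $P'=P$; otherwise let $P'$ be $P$ together with one singularity. There is a connected double covering $X\to Y$ ramified exactly above $P'$, and $X$ has genus $2g-1+|P'|/2$. Let $\omega$ be the pull-back of $\alpha$. The singularities of $(X,\omega)$ are exactly the points above $P\cup\Sigma$. By \cite{GJ} or \cite{Vo}, we therefore have:

\begin{enumerate}
\item[(F3)] The groups $\SL(X,\omega)$ and $D(\Aff(Y,\alpha)_P)$ have a common subgroup of finite index.
\end{enumerate}

There are only finitely many double coverings ramified above $P'$. Hence, if $P$ consists of periodic points of $\phi$, then a power of $\phi$ lifts to $X$.

\subsection{Cylinders and Multitwists}\label{cylinders}
By \cite{V}, the fixed direction of a parabolic affine diffeomorphism decomposes $Y$ into cylinders $\mathcal C_i$. Let $c_i\in\Lambda$ be the holonomy of the core curve of $\mathcal C_i$. Let $e_i\in\Lambda$ be that of a saddle connection crossing $\mathcal C_i$, and let $z_i$ be the initial point of this saddle connection. A path in the closed cylinder from $z_i$ to a point $p$ has holonomy
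\begin{equation}\label{coords}
s\,c_i+r\,e_i,\qquad s\in\R,\quad 0\le r\le1 .
\end{equation}
The number $r$ is the {\em splitting ratio} of \cite{HS2}, and $s$ is defined modulo $1$.

Some power $T$ of the given diffeomorphism is a {\em multitwist}. That is, there are non-zero integers $k_i$ such that $T$ acts on $\mathcal C_i$ by $(s,r)\mapsto(s+k_ir,\,r)$. In particular, a point of finite orbit under $T$ has rational splitting ratio.

Let $m$ be the largest number of parallel cylinders on $(Y,\alpha)$. The core curves of parallel cylinders are disjoint and pairwise non-homotopic, so $m\le 3g-3$. If $g=2$ and there is only one singularity, then $m\le2$: three such curves would cut $Y$ into two pieces, each containing a singularity.

\section{Some Elementary Tools}\label{tools}

From now on, $(Y,\alpha)$ has a hyperbolic affine diffeomorphism, and $d\ge2$.

\subsection{The Torsion Class}

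\begin{defin}
A point $p\in Y$ is {\em algebraic} if $\hol(c)\in K^2$ for a path $c$ from $\Sigma$ to $p$. Its {\em torsion class} $\tau(p)$ is the class of $\hol(c)$ in $K^2/\Lambda\cong(\Q/\Z)^{2d}$.
\end{defin}

Two such paths differ by a relative cycle, so the choice of $c$ does not matter. An affine diffeomorphism $h$ preserves the set of algebraic points, and $\tau(hp)=Dh\,\tau(p)$. Thus $h$ preserves the order of the torsion class.

\begin{lem}\label{perAlg}
The periodic points of a hyperbolic $\phi$ are algebraic.
\end{lem}

\noindent{\bf Proof}
If $\phi^k(p)=p$, then $\phi^k c-c$ is a relative cycle. Hence $(D\phi^k-I)\hol(c)\in\Lambda$, and $D\phi^k-I$ is invertible over $K$. \qed

\subsection{The Offset}
Fix a triangulation of $Y$ by saddle connections, and an embedding $\sigma\ne\mathrm{id}$. On each triangle there is a unique constant $\mathbb C^2$-valued $1$-form whose integral along each edge $e$ is $\hol(e)^\sigma$. These fit together to give a closed piecewise constant form $\eta$, which is $\R^2$-valued if $\sigma$ is real. For every relative cycle $c$,
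\begin{equation}\label{etaPeriods}
\int_c\eta=\hol(c)^\sigma .
\end{equation}
For $h\in\Aff(Y,\alpha)$, write $M_h=(Dh)^\sigma$.

\begin{defin}
Let $c$ be a path from $\Sigma$ to $p$. The {\em offset} of an algebraic point $p$ is
\[U(p)=\hol(c)^\sigma-\int_c\eta .\]
For an arbitrary point $p$, and $h\in\Aff(Y,\alpha)$, we let
\[G_h(p)=\int_c\eta-M_h^{-1}\int_{hc}\eta .\]
\end{defin}

By \eqref{etaPeriods}, neither expression depends on $c$. The function $G_h$ is continuous on all of $Y$. Directly from the definitions,
\begin{align}
M_h^{-1}U(hp)&=U(p)+G_h(p),\label{offsetRule}\\
G_{h'h}(p)&=G_h(p)+M_h^{-1}G_{h'}(hp).\label{cocycle}
\end{align}
We write $U_\sigma$ when several embeddings are in use.

\begin{lem}\label{counting}
Fix $N\geq 1$. For $R\ge1$, there are $O(R^{2(d-1)})$ algebraic points $p$ such that $N\tau(p)=0$ and $|U_\sigma(p)|\le R$ for all $\sigma\ne\mathrm{id}$.
\end{lem}

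\noindent{\bf Proof}
Choose a vertex of each triangle. A point $p$ is determined by a triangle containing it and by the holonomy $v$ of the segment from the chosen vertex to $p$. Here $v\in N^{-1}\Lambda$, the vector $v$ is bounded, and $v^\sigma=U_\sigma(p)+O(1)$. Since $N^{-1}\Lambda$ is a lattice in $\R^{2d}$, the estimate follows. \qed

\section{Removing the Cusps}\label{removing}

We show that the torsion classes of points preserved by a parabolic element lie in at most $m$ proper subtori. The subtori depend on the parabolic element, and there are infinitely many of them. Modulo a prime, however, there are few enough that they can all be avoided.

For a prime $\ell$, let $\tau_\ell(p)$ be the $\ell$-primary component of $\tau(p)$. It is an integer multiple of $\tau(p)$. We identify the elements of $K^2/\Lambda$ that are killed by $\ell$ with $\Lambda/\ell\Lambda$, by way of $u\mapsto u/\ell$. For a $\Q$-subspace $W\subset K^2$, let $\overline W$ be the image of $W\cap\Lambda$ in $\Lambda/\ell\Lambda$. Since $W\cap\Lambda$ is a direct summand of $\Lambda$, the dimension of $\overline W$ over $\Z/\ell\Z$ is $\dim_\Q W$.

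\begin{lem}\label{subtori}
Let $h\in\Aff(Y,\alpha)$ be parabolic. There are a $K$-line $B\subset K^2$, and $\Q$-subspaces $W_1,\dots,W_m$ of dimension $d+1$ containing $B$, with the following property. If $p$ is an algebraic point of finite orbit under $h$, and $\tau_\ell(p)=u/\ell$ with $u\in\Lambda/\ell\Lambda$, then $u\in\overline W_1\cup\dots\cup\overline W_m$.
\end{lem}

\noindent{\bf Proof}
We use the notation of \S\ref{cylinders}. The vectors $c_i$ are parallel and lie in $K^2$, so they span a single $K$-line $B$. Let $W_i=B+\Q e_i$, repeating one of these if there are fewer than $m$ cylinders.

Suppose that $p$ lies in the closure of $\mathcal C_i$. The vector \eqref{coords} lies in $K^2$, and $r$ is rational. Hence $s\,c_i\in B$, and $\tau(p)$ lies in the subgroup $(W_i+\Lambda)/\Lambda$. So does its multiple $u/\ell$. Thus $u$ has a representative in $W_i\cap\Lambda$. \qed

\bigskip

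The periodic points of a hyperbolic element obey no such constraint.

\begin{lem}\label{allClasses}
Let $\phi$ be hyperbolic, and let $\ell$ be a prime not dividing $[\Lambda:\Lambda_0]$. For each $u\in\Lambda/\ell\Lambda$, there is a periodic point $p$ of $\phi$ with $\tau_\ell(p)=u/\ell$.
\end{lem}

\noindent{\bf Proof}
We may represent $u$ by an element of $\Lambda_0$. Replacing $\phi$ by a power, we may assume that $\phi$ fixes a singularity $z$, that $A=D\phi$ has an eigenvalue $\lambda>1$, and that $A$ acts trivially on $\Lambda_0/\ell\Lambda_0$.

Holonomy gives a surjection from $\pi_1(Y,z)$ to the finite group $\mathcal G=\Lambda_0/(A-I)\Lambda_0$. Let $Y'\to Y$ be the corresponding unramified covering. Its points are classes of paths starting at $z$. Two paths are equivalent if they have the same endpoint and their holonomies differ by an element of $(A-I)\Lambda_0$. The rule $c\mapsto\phi c$ defines an affine lift $\phi'$ of $\phi$.

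Let $\delta\in\mathcal G$ be the class of $(A-I)u/\ell\in\Lambda_0$, regarded as a deck transformation. Both $\delta$ and $\phi'$ preserve the plane in $H^1(Y';\R)$ spanned by the real and imaginary parts of the pull-back of $\alpha$. They hence preserve its symplectic complement. On the plane, $\delta$ acts trivially and $\phi'$ has eigenvalues $\lambda^{\pm1}$. On the complement, $\phi'$ has spectral radius less than $\lambda$, by (F1). The Lefschetz number of $\delta^{-1}\phi'^{\,k}$ is therefore $-\lambda^k+o(\lambda^k)$, and this map has a fixed point for all large $k$.

Take such a $k$ with $k\equiv1\bmod\ell$. The fixed point is represented by a path from $z$ to a fixed point $p$ of $\phi^k$. The holonomy $v$ of this path satisfies
\[(A^k-I)v\in (A-I)u/\ell+(A-I)\Lambda_0 .\]
With $S=I+A+\dots+A^{k-1}$, this says that $Sv\in u/\ell+\Lambda_0$. Now $S\equiv kI\equiv I$ on $\Lambda_0/\ell\Lambda_0$. Thus $S$ is invertible on $\Lambda_0\otimes\Z_\ell$, and its inverse is also congruent to $I$ modulo $\ell$. Hence $v\in u/\ell+\Lambda_0\otimes\Z_\ell$, which is to say that $\tau_\ell(p)=u/\ell$. \qed

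\begin{prop}\label{fewPoints}
Let $\phi$ be hyperbolic. There is a set $P_0$ of at most $m+3$ regular periodic points of $\phi$ such that no parabolic affine diffeomorphism preserves a finite set containing $P_0$.
\end{prop}

\noindent{\bf Proof}
Let $\mathcal O$ be the ring of integers of $K$. Let $\ell$ be a large prime, so that $\ell$ is unramified in $K$, does not divide $[\Lambda:\Lambda_0]$, and is such that $\Lambda$ and $\mathcal O^2$ have the same localization at $\ell$. Then $\Lambda/\ell\Lambda=(\mathcal O/\ell\mathcal O)^2$, and $\mathcal O/\ell\mathcal O$ is a product of fields of orders $\ell^{f_j}$, with $\sum f_j=d$.

If $B$ is a $K$-line, then $B\cap\mathcal O^2$ is a direct summand of rank one of the $\mathcal O$-module $\mathcal O^2$. Thus $\overline B$ is a point of $\mathbb P^1(\mathcal O/\ell\mathcal O)$. This leaves at most $\prod(\ell^{f_j}+1)\le2^d\ell^d$ possibilities for $\overline B$. Each is contained in $(\ell^d-1)/(\ell-1)\le2\ell^{d-1}$ subspaces of dimension $d+1$.

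Let $k=m+3$. Call $(u_1,\dots,u_k)\in(\Lambda/\ell\Lambda)^k$ {\em bad} if all of its entries lie in a union of $m$ subspaces of dimension $d+1$ that contain a common $\overline B$. The number of bad tuples is at most
\[2^d\ell^d\cdot(2\ell^{d-1})^m\cdot(m\ell^{d+1})^k .\]
There are $\ell^{2dk}$ tuples in all. The proportion of bad ones is thus $O(\ell^{\,d-3(d-1)})$, and this is $O(1/\ell)$ because $d\ge2$.

Fix $\ell$ and a tuple that is not bad. By Lemma \ref{allClasses}, there are periodic points $p_j$ of $\phi$ with $\tau_\ell(p_j)=u_j/\ell$. Let $P_0$ consist of those $p_j$ that are regular. If a parabolic element preserved a finite set containing $P_0$, then every $p_j$, regular or not, would have finite orbit under it. By Lemmas \ref{perAlg} and \ref{subtori}, the tuple would be bad. \qed

\bigskip

\noindent{\bf Proof of Theorem \ref{thmNoParab}}
The trace of $D\phi$ is irrational, so $g\geq2$ and $d\ge2$. Enlarge $P_0$ to a set $P$ of exactly $m+3\le3g$ regular periodic points of $\phi$, and form the covering of \S\ref{coverings}. It has at most $3g+1$ branch points, and a power of $\phi$ lifts. The group $\Aff(Y,\alpha)_P$ has no parabolic element. Non-zero powers of parabolic elements are parabolic, so by (F3) neither has $\SL(X,\omega)$. \qed

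\bigskip

\noindent{\bf Proof of Corollary \ref{corFields}}
Pankau \cite{P} shows that every totally real field is $\Q(\lambda+\lambda^{-1})$ for the dilatation $\lambda$ of some pseudo-Anosov map. Passing if necessary to the covering that orients its foliations, we may assume that this map is an affine diffeomorphism of a translation surface. Apply Theorem \ref{thmNoParab}. By (F2), the trace field is unchanged.

Suppose that a power of the lifted map arose from Thurston's construction \cite{Th1}. It would then be affine for a flat structure for which the two multitwists are affine and parabolic. The invariant foliations of a pseudo-Anosov map are unique, so this flat structure would be affinely equivalent to that of $(X,\omega)$. But $(X,\omega)$ has no parabolic element. \qed

\section{Infinitely Generated Groups}\label{infGen}

With no parabolic directions available, we must fill out the limit set with hyperbolic elements. We find these by the pigeonhole principle. By Lemma \ref{perAlg}, the following implies Theorem \ref{thmDichotomy}(b).

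\begin{prop}\label{sameLimit}
Let $H\subset\Aff(Y,\alpha)$ be non-elementary, with non-discrete image in $\prod_{\sigma\ne\mathrm{id}}\SL(2,\mathbb C)$. Then $\mathcal L(H_P)=\mathcal L(H)$ for every finite set $P$ of algebraic points.
\end{prop}

\noindent{\bf Proof}
Let $n=|P|$, and choose $\epsilon>0$ with $(1+\epsilon)^{2(d-1)n}<2$.

We first construct a Schottky subgroup with small conjugates. There are $h_j\in H$, with distinct derivatives, such that $(Dh_j)^\sigma\to I$ for all $\sigma\ne\mathrm{id}$. Since $D(H)$ is discrete, we may pass to a subsequence with an attracting point $\xi_+$ and a repelling point $\xi_-$ in $\mathcal L(H)$. That is, $Dh_j\to\xi_+$ locally uniformly on the complement of $\xi_-$ in the circle. If $\xi_+=\xi_-$, we replace $h_j$ by $h_jfh_jf^{-1}$, where $f\in H$ is a fixed element that moves $\xi_+$. We may thus assume that $\xi_+\ne\xi_-$.

Now choose $f\in H$ that sends $\{\xi_+,\xi_-\}$ to a disjoint pair. Take disjoint closed intervals about these four points, small enough that they do not cover $\mathcal L(H)$. For large $j$, the elements $a=h_j$ and $b=fh_jf^{-1}$ play ping-pong on these intervals. They then freely generate a group $\mathcal S$ whose non-trivial elements are hyperbolic, with $\mathcal L(\mathcal S)\ne\mathcal L(H)$. For large $j$, all $(Da)^\sigma$ and $(Db)^\sigma$ with $\sigma\neq\mathrm{id}$ also have norm at most $1+\epsilon$.

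We claim that any set $Q$ of $n$ algebraic points is fixed pointwise by a non-trivial element of $\mathcal S$. Let $w$ be one of the $2^k$ positive words of length $k$ in $a$ and $b$. By \eqref{offsetRule}, for $p\in Q$,
\[|U_\sigma(wp)|\le(1+\epsilon)^k\,(\,|U_\sigma(p)|+Ck\,),\]
where $C$ depends only on $a$ and $b$. The order of $\tau(wp)$ is that of $\tau(p)$. By Lemma \ref{counting}, the number of possible restrictions of $w$ to $Q$ is
\[O\big(\,(k(1+\epsilon)^k)^{2(d-1)n}\,\big).\]
This is less than $2^k$ for large $k$. Two distinct words $w,w'$ therefore agree on $Q$, and $w^{-1}w'$ is the required element.

For $h\in H$, apply the claim to $Q=h^{-1}P$. We find that $H_P$ contains a hyperbolic element of $h\mathcal Sh^{-1}$. Hence $\mathcal L(H_P)$ meets $h\mathcal L(\mathcal S)$ for every $h\in H$.

Finally, let $J$ be an open interval that meets $\mathcal L(H)$. The pairs of fixed points of hyperbolic elements are dense in $\mathcal L(H)\times\mathcal L(H)$. Thus some hyperbolic element of $H$ has its attracting point in $J$ and its repelling point outside of $\mathcal L(\mathcal S)$. A high power $h$ of this element satisfies $h\mathcal L(\mathcal S)\subset J$. So $\mathcal L(H_P)$ meets $J$. \qed

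\bigskip

The next fact is well known; we include the short argument.

\begin{lem}\label{nonDiscrete}
If $\SL(Y,\alpha)$ is a lattice and $K$ is quadratic, then the conjugate group $\SL(Y,\alpha)^\sigma$ is not discrete.
\end{lem}

\noindent{\bf Proof}
Suppose otherwise, and pass to a torsion-free subgroup of finite index. Galois conjugation is then an isomorphism of finitely generated Fuchsian groups, and it preserves the property of being parabolic in both directions. By \cite{Tu}, it is induced by a homeomorphism of limit sets. Both groups are thus lattices, and they define two hyperbolic structures of finite area on one surface.

An affine diffeomorphism $h$ acts on the quotient $\Lambda_0\otimes\R$ of $H_1(Y;\R)$ as $Dh\oplus M_h$. By (F1), every closed geodesic is strictly shorter in the second structure than in the first. This is impossible, by Theorem 3.1 of \cite{Th2}. \qed

\bigskip

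\noindent{\bf Proof of Theorem \ref{thmNoCusps}}
By \cite{C} or \cite{Mc1}, there is a Veech surface $(Y,\alpha)$ of genus two, with one singularity and with trace field $K$. Here $m\le2$. Choose a hyperbolic $\phi$. Enlarge the set $P_0$ of Proposition \ref{fewPoints}, which has at most five elements, to a set $P$ of exactly $2g-7\ge5$ regular periodic points of $\phi$. The covering $(X,\omega)$ of \S\ref{coverings} has $2g-6$ branch points, and so has genus $g$. Its trace field is $K$.

As in the proof of Theorem \ref{thmNoParab}, the Veech group of $(X,\omega)$ has no parabolic element. It is of the first kind, by Lemma \ref{nonDiscrete}, Proposition \ref{sameLimit} and (F3). If it were finitely generated, it would be a lattice without parabolic elements, hence cocompact. No Veech group is cocompact.

A saddle connection of $(X,\omega)$ projects to a segment joining algebraic points, so its holonomy lies in $K^2$. On a Veech surface with quadratic trace field, every such direction is completely periodic, see the appendix of \cite{Mc2}. It is then also completely periodic on the covering. \qed

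\section{Cyclic Stabilizers}\label{cyclic}

In this section, $H$ is finitely generated, $\sigma\ne\mathrm{id}$ is real, and $H^\sigma$ is discrete. The matrix $M_h$ is parabolic exactly when $h$ is. If $h$ is hyperbolic, then $M_h$ has infinite order and is not parabolic; by discreteness, it is hyperbolic.

\subsection{An Equation for Periodic Points}
Let $\gamma\in H$ be hyperbolic. Choose a linear form $\beta_\gamma$ on $\R^2$, of norm one, such that $\beta_\gamma M_\gamma=\nu\beta_\gamma$ with $|\nu|>1$. By \eqref{cocycle}, the limit
\[u_\gamma=\lim_{k\to\infty}\beta_\gamma G_{\gamma^k}
=\sum_{k\ge0}\nu^{-k}\,\beta_\gamma G_\gamma\circ\gamma^k\]
exists uniformly, and is continuous on $Y$.

Let $\Delta\subset Y\setminus\Sigma$ be a Euclidean disk. Fix a path from $\Sigma$ to its center. For $p\in\Delta$, let $c_p$ be this path followed by the segment to $p$. Define a continuous function on $\Delta$ by
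\[f_\gamma(p)=\beta_\gamma\int_{c_p}\eta\;-\;u_\gamma(p).\]

\begin{lem}\label{equation}
The function $f_\gamma$ is constant on segments in the contracting direction of $D\gamma$. If $p\in\Delta$ is a periodic point of $\gamma$, then $f_\gamma(p)=\beta_\gamma(\hol(c_p)^\sigma)$.
\end{lem}

\noindent{\bf Proof}
By the definition of $G_{\gamma^k}$,
\[f_\gamma(p)=\lim_{k\to\infty}\nu^{-k}\beta_\gamma\int_{\gamma^kc_p}\eta .\]
The increment of $f_\gamma$ along a segment $I$ is thus the limit of $\nu^{-k}\beta_\gamma\int_{\gamma^kI}\eta$. This vanishes if $\gamma$ contracts $I$.

If $p$ is periodic, then $U(\gamma^kp)$ is bounded. By \eqref{offsetRule},
\[\beta_\gamma U(p)+u_\gamma(p)=\lim\nu^{-k}\beta_\gamma U(\gamma^kp)=0,\]
and this is the second assertion. \qed

\subsection{Compactness}
We show that the functions $u_\gamma$ are equicontinuous. We begin with the contribution of the cusps.

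\begin{lem}\label{twist}
Let $T$ be a multitwist, and let $w\ne0$ be a vector fixed by $M_T$. There is a bounded function $\psi:Y\to\R^2$ such that, for all $n\in\Z$,
\[G_{T^n}(p)=\psi(p)-M_T^{-n}\psi(T^np).\]
The component $\psi'$ of $\psi$ orthogonal to $w$ is continuous.
\end{lem}

\noindent{\bf Proof}
Let $c$ be a path from $z_i$ to $p$ in the closed cylinder $\mathcal C_i$, with holonomy as in \eqref{coords}. Set
\[\psi(p)=\int_c\eta-s\,c_i^\sigma-r\,e_i^\sigma .\]
By \eqref{etaPeriods}, this is well defined and continuous on the closed cylinder, taken before its boundary is glued. For a point on the boundary of a cylinder, we choose any one of the adjacent sides; such a point is fixed by $T$.

We have $M_Tc_i^\sigma=c_i^\sigma$ and $M_Te_i^\sigma=e_i^\sigma+k_ic_i^\sigma$. The path $T^nc$ has coordinates $(s+nk_ir,\,r)$. Therefore
\[\int_{T^nc}\eta-\psi(T^np)=M_T^n\Big(\int_c\eta-\psi(p)\Big),\]
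which is the stated formula.

All $c_i^\sigma$ are parallel to $w$. Suppose that $p$ lies on a boundary saddle connection, and let $c'$ be the part of this saddle connection that leads to $p$. Then \eqref{etaPeriods} gives $\psi(p)\equiv\int_{c'}\eta$ modulo $\R w$, from either side. Similarly, $\psi\equiv0$ modulo $\R w$ at the singularities. Hence $\psi'$ is continuous. \qed

\begin{lem}\label{compact}
The set of $u_\gamma$, with $\gamma\in H$ hyperbolic, is relatively compact in $C(Y)$.
\end{lem}

\noindent{\bf Proof}
Let $o\in\mathbb H^2$ be the point fixed by $\mathrm{SO}(2)$. Given $\gamma$, write $\beta=\beta_\gamma$. Let $\rho(t)$ be the unit speed ray from $o$ to the limit of $M_\gamma^{-k}o$. This boundary point corresponds to the line $\ker\beta$.

We first approximate the ray by orbit points. We claim that there are a constant $R$, a finite set $F\subset H$ and finitely many multitwists $T_i\in H$, all independent of $\gamma$, with the following property. There are times $0=t_0\le t_1\le\cdots$ with $t_{j+3}\ge t_j+1$, and elements $h_0=1,h_1,\dots$ of $H$, such that:
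\begin{itemize}
\item $M_{h_j}^{-1}o$ is within distance $R$ of $\rho(t_j)$;
\item each step $s_j=h_{j+1}h_j^{-1}$ either lies in $F$ or is a power of some $T_i$.
\end{itemize}

Indeed, $H^\sigma$ is geometrically finite. All of the rays lie in a fixed neighborhood of the convex hull of its limit set. Remove from this neighborhood an invariant family of disjoint open horodisks, based at the parabolic points and not containing $o$. The group acts cocompactly on what remains. Given one time, let the next be the first time, at least one unit later, at which the ray is outside of the horodisks. At each of these times, choose a nearby orbit point. Two consecutive orbit points are either a bounded distance apart, or are both a bounded distance from one horocycle. In the first case the step lies in a finite set $F$. In the second case, after enlarging $F$, it lies in $F\,T_i^n\,F$, where the $T_i$ represent the finitely many cusps. We split such a step into three. This proves the claim.

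In an orthonormal basis whose first vector spans $\ker\beta$, the matrix $M_{h_j}^{-1}$ is $\operatorname{diag}(e^{t_j/2},e^{-t_j/2})$ times a bounded matrix. Hence
\begin{equation}\label{decay}
\|\beta M_{h_j}^{-1}\|=O(e^{-t_j/2}).
\end{equation}
Here and below, implied constants are independent of $\gamma$. By \eqref{cocycle},
\[E_j:=\beta G_{h_{j+1}}-\beta G_{h_j}=\beta M_{h_j}^{-1}\,G_{s_j}\circ h_j .\]
If $s_j\in F$, then $E_j=O(e^{-t_j/2})$. If $s_j=T_i^n$, let $\psi_i$ and $w_i$ be as in Lemma \ref{twist}. Then
\[E_j=\beta M_{h_j}^{-1}\psi_i\circ h_j-\beta M_{h_{j+1}}^{-1}\psi_i\circ h_{j+1}.\]
Since $M_{h_j}^{-1}w_i=M_{h_{j+1}}^{-1}w_i$, this gives
\begin{equation}\label{cuspStep}
E_j=\beta M_{h_j}^{-1}\psi_i'\circ h_j+O(e^{-t_{j+1}/2}).
\end{equation}
In either case $E_j=O(e^{-t_j/2})$, so that $\beta G_{h_j}$ converges uniformly.

The limit is $u_\gamma$. For, the ray is asymptotic to the axis of $M_\gamma$, so for this fixed $\gamma$ the gaps $t_{j+1}-t_j$ are bounded. There are thus indices $j(k)\to\infty$ such that the elements $\gamma^kh_{j(k)}^{-1}$ lie in a finite set. By \eqref{cocycle} and \eqref{decay}, $\beta G_{\gamma^k}-\beta G_{h_{j(k)}}\to0$.

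Now fix $t>0$, and let $J$ be the last index with $t_J\le t$. The terms $E_j$ with $j>J$ sum to $O(e^{-t/2})$. Using \eqref{cuspStep} for $j=J$ if needed, we obtain
\[u_\gamma=\beta\,\big(G_{h_J}+M_{h_J}^{-1}\,\chi\circ h_J\big)+O(e^{-t/2}).\]
Here $\chi$ is one of the finitely many continuous functions $\psi_i'$ or $G_s$, $s\in F$. By discreteness, $h_J$ lies in a finite set that depends only on $t$. Thus every $u_\gamma$ is within $O(e^{-t/2})$ of a compact subset of $C(Y)$ that depends only on $t$. The set of all $u_\gamma$ is therefore totally bounded. \qed

\subsection{Passing to the Limit}

\begin{prop}\label{cyclicStab}
Let $\phi\in H$ be hyperbolic, and let $P_n$ be the set of fixed points of $\phi^{n!}$. For some $n$, the group $\langle\phi\rangle$ has finite index in $H_{P_n}$.
\end{prop}

\noindent{\bf Proof}
Each $H_{P_n}$ contains $\phi$. If the proposition fails, then each $H_{P_n}$ is non-elementary. It then contains a hyperbolic $\gamma_n$ whose contracting direction $\xi_n$ is not an eigendirection of $D\phi$. Conjugating $\gamma_n$ by a power of $\phi$, we may assume that the $\xi_n$ lie in a compact set of directions that avoids both eigendirections. By Lemma \ref{compact}, along a subsequence,
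\[\xi_n\to\xi,\qquad\beta_{\gamma_n}\to\beta,\qquad u_{\gamma_n}\to u\ \text{ uniformly}.\]
The forms $\beta_\phi$ and $\beta_{\phi^{-1}}$ are linearly independent, so we can write $\beta=a\beta_\phi+b\beta_{\phi^{-1}}$. Since $\beta\ne0$, we may assume that $a\ne0$, exchanging $\phi$ and $\phi^{-1}$ if necessary.

On any disk $\Delta$ as above, the functions $f_{\gamma_n}$ converge uniformly to a continuous function $f$ that is constant in the direction $\xi$. A periodic point $p\in\Delta$ of $\phi$ lies in $P_n$ for all large $n$, and is then periodic for $\gamma_n$. By Lemma \ref{equation},
\[f(p)=\beta(\hol(c_p)^\sigma)=a\,f_\phi(p)+b\,f_{\phi^{-1}}(p).\]
The periodic points are dense, so $f=af_\phi+bf_{\phi^{-1}}$ on all of $\Delta$.

The three functions in this identity are constant in three distinct directions. Choose linear forms $x,y$ on $\R^2$ such that $f_\phi$ depends only on $x$, $f_{\phi^{-1}}$ only on $y$, and $f$ only on $x+y$. Locally, the identity reads
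\[f(x+y)=a\,f_\phi(x)+b\,f_{\phi^{-1}}(y).\]
For small $t$, it follows that
\[a\,\big(f_\phi(x+t)-f_\phi(x)\big)=b\,\big(f_{\phi^{-1}}(y+t)-f_{\phi^{-1}}(y)\big).\]
The left hand side is thus independent of $x$. As $f_\phi$ is continuous and $a\ne0$, we conclude that $f_\phi$ is an affine function of $x$.

On overlapping disks, the functions $f_\phi$ differ by constants. Since $Y\setminus\Sigma$ is connected, they all have the same slope $\kappa$. Summing increments around closed curves, and using \eqref{etaPeriods}, we find that
\[\beta_\phi(v^\sigma)=\kappa\,x(v)\]
for all $v\in\Lambda_0$, and hence for all $v\in K^2$. Choose $v$ for which the left hand side is non-zero, and replace $v$ by $\theta v$ with $\theta\in K$. This gives $\sigma(\theta)=\theta$ for all $\theta\in K$, a contradiction. \qed

\bigskip

\noindent{\bf Proof of Theorem \ref{thmDichotomy}}
Parts (a) and (b) are Propositions \ref{cyclicStab} and \ref{sameLimit}. If $K$ is quadratic and $H$ is finitely generated, then exactly one of the two parts applies, according to whether $H^\sigma$ is discrete.

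The group $H^\sigma$ contains a non-abelian free group, so it is non-elementary. Such a subgroup of $\SL(2,\R)$ is discrete if and only if it has no elliptic element of infinite order, see Theorem 8.4.1 of \cite{B}. If $M_h$ is elliptic of infinite order, then $Dh$ has infinite order and is not parabolic, so $h$ is hyperbolic. Conversely, the conjugate of a hyperbolic element has infinite order. \qed

\bigskip

\noindent{\bf Proof of Corollary \ref{corCyclic}}
Apply Theorem \ref{thmDichotomy}(a) to $H=\Aff(Y,\alpha)$. Form the covering of \S\ref{coverings} ramified above the regular points of $P$, and use (F3). \qed

\end{document}
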